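\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{tcolorbox}
\usepackage{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\NF}{N_{\mathrm{F}}}
\newcommand{\Ent}{\mathrm{Ent}}
\newcommand{\kl}{\mathrm{kl}}
\newcommand{\inr}[1]{\left\langle #1 \right\rangle}
\newcommand{\wh}{\widehat}
\newcommand{\wt}{\widetilde}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{question}{Question}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}

\begin{document}

\title{The sample complexity of stable mean estimation with respect to general norms}
\author{Claude}
\date{Autonomous unpublished manuscript}
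\maketitle

\begin{abstract}
We ask how many observations are needed to estimate the mean of a heavy-tailed random vector in $\R^d$, with given accuracy and confidence, in an arbitrary norm. For estimators that tolerate perturbations of the data proportional to the accuracy, we show that a packing quantity defined by a single observation gives the answer, up to constant factors in the accuracy and an arbitrarily small power of $d$. This follows from a general converse to Fano's inequality, which needs neither a convex model nor a linear structure. The converse also characterizes agnostic uniform mean estimation, and hence learning in total variation, for arbitrary totally bounded families of distributions. In that generality the loss we incur cannot be avoided.
\end{abstract}

\section{Introduction}

Let $\|\cdot\|$ be a norm on $\R^d$ with dual unit ball ${\cal B}^\circ$. Let $X_1,\ldots,X_N$ be independent copies of a random vector that has mean $\mu$ and covariance matrix $\Sigma$, and possibly no further moments. The following problem was posed by Lugosi and Mendelson \cite{LM}.

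\begin{tcolorbox}
For which triples $(N,\epsilon,\delta)$ is there an estimator $\wh\mu_N$ such that $\|\wh\mu_N-\mu\|\le\epsilon$ with probability at least $1-\delta$?
\end{tcolorbox}

Two candidate answers have been studied. Let $G$ be the centred Gaussian vector with covariance $\Sigma$, let $Y_N=N^{-1/2}\sum_{i}\varepsilon_i(X_i-\mu)$ with independent random signs $\varepsilon_i$, and let $R^2=\sup_{t\in{\cal B}^\circ}\inr{\Sigma t,t}$. For $N\gtrsim\log(2/\delta)$, the median-of-means estimator of \cite{LM} has accuracy of the order of
\begin{equation}\label{eq:LM}
\frac{1}{\sqrt N}\left(\E\|Y_N\|+\E\|G\|+R\sqrt{\log(2/\delta)}\right).
\end{equation}
Gaussian data show that the last two terms are needed \cite{DL}. So the candidates are \eqref{eq:LM} with its first term, and \eqref{eq:LM} without it.

Neither is correct in general. For the $\ell_\infty$ norm and identity covariance, Aden-Ali et al.\ \cite{ACHLZ} show that the optimal accuracy is of the order of $\sqrt{\log(d/\delta)/N}$ when $N\gtrsim\log(d/\delta)$, although \eqref{eq:LM} can be as large as $\sqrt d/N$. For smaller $N$ it is of the order of $(d/\delta)^{1/(2\lceil N/2\rceil)}$, which can be far above the Gaussian rate. Their arguments work coordinate by coordinate, and do not suggest what the answer should be for a general norm.

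We give an answer for every norm, under one additional requirement on the estimator: its accuracy should survive when each observation is moved by a small fraction of that accuracy. We call such an estimator \emph{stable}. The estimator of \cite{LM} is stable: if every observation moves by at most $\rho$, so does every block mean, and widening its slabs by $\rho$ adds $2\rho$ to the error bound.

To be precise, let $\cS$ be a convex set of positive semidefinite matrices, which represents what is known about the covariance. It may be a single matrix, or the set of all matrices with a given bound on $R$ or on the trace. For $x\in\R^d$ and $\rho\ge0$, let $\cP_x(\rho)$ be the set of distributions of the random vectors
\begin{equation}\label{eq:model}
x+W+V,\quad\text{where }\ \E W=0,\quad \E\, W\otimes W\preceq\Sigma\ \text{ for some }\Sigma\in\cS,\quad \|V\|\le\rho .
\end{equation}
Here $V$ may depend on $W$ in any way. Let $N^*(\rho,\epsilon,\delta)$ be the smallest $N\ge1$ for which some estimator is within $\epsilon$ of $x$ with probability at least $1-\delta$, whenever the sample is drawn i.i.d.\ from a member of $\cP_x(\rho)$. Throughout, $0<\delta\le1/10$, and $D(P\|Q)$ denotes the Kullback--Leibler divergence.

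There are two familiar reasons for estimation to be impossible.
\begin{description}
\item{$\bullet$} \emph{Too many alternatives.} If $M$ distributions with well-separated means are all within divergence $a$ of one distribution $Q$, then about $(\log M)/a$ observations are needed to tell them apart. This is Fano's inequality.
\item{$\bullet$} \emph{Atypical samples.} If $D(P'\|P)\ll\log(1/\delta)/N$, then an estimator that has confidence $1-\delta$ under $P$ must usually succeed on samples from $P'$ as well.
\end{description}
The following quantity combines the two.

\begin{tcolorbox}
The \emph{Fano number} $\NF(\rho,\epsilon,\delta)$ is the supremum of all $n>0$ for which there exist
\begin{description}
\item{$\bullet$} $M\ge2$ points $x_1,\ldots,x_M$ whose mutual distances exceed $\epsilon$,
\item{$\bullet$} distributions $P_l\in\cP_{x_l}(\rho)$, and arbitrary distributions $P'_1,\ldots,P'_M$ and $Q$,
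\end{description}
such that for every $l\le M$,
\begin{equation}\label{eq:witness}
D(P'_l\|Q)\le\frac{\log M}{n}\qquad\text{and}\qquad D(P'_l\|P_l)\le\frac{\log(1/\delta)}{n}.
\end{equation}
Such a collection is called a \emph{witness} for $n$. If there is none for any $n$, then $\NF=0$.
\end{tcolorbox}

The definition involves only distributions of a single observation. Gaussian witnesses give the entropic lower bound of \cite{LM}, and witnesses with $M=2$ give the last term of \eqref{eq:LM}. The small-sample behaviour in $\ell_\infty$ also has a simple witness. Let $Q$ have independent coordinates, equal to $p^{-1/2}$ with probability $p$ and to $0$ otherwise, and let $P_l=P'_l$ be $Q$ conditioned on its $l$-th coordinate being nonzero. This is a witness for $n=\log d/\log(1/p)$, with means at distance $(1-p)d^{1/(2n)}$.

\begin{tcolorbox}
\begin{question}\label{qu:main}
Are these the only obstructions? In other words, do about $\NF$ observations suffice for every norm and every confidence level?
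\end{question}
\end{tcolorbox}

The standard way of matching Fano's inequality is to test between all pairs of points in a net. That works when the loss is comparable to the Hellinger distance. A general norm is unrelated to that distance, and the union bound over a net can then waste a factor of the order of $d$ in the sample size. Convex duality is not directly available either, because the distributions with covariance at most $\Sigma$ and unrestricted mean do not form a convex set.

Our main result answers Question \ref{qu:main} affirmatively, up to an arbitrarily small power of the dimension.

\begin{theorem}\label{thm:main}
For every norm on $\R^d$, every convex set $\cS$, every $\rho>0$, $K\ge2$ and $\delta\le1/10$, and every integer $j\ge1$,
\begin{align}
N^*\big(\rho,K\rho/2,\delta\big)&\ \ge\ \frac1{30}\,\NF(\rho,K\rho,\delta),\label{eq:main-lower}\\
N^*\big(\rho,8(K+1)^j\rho,\delta\big)&\ \le\ 40j^2\big(d\log(7d^2K)\big)^{1/j}\,\big(1+\NF(\rho,K\rho,\delta)\big).\label{eq:main-upper}
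\end{align}
The estimator behind \eqref{eq:main-upper} does not need i.i.d.\ data. It suffices that the conditional distribution of each observation, given the previous ones, belongs to $\cP_x(\rho)$.
\end{theorem}

The factors lost between \eqref{eq:main-lower} and \eqref{eq:main-upper} do not depend on the norm, on $\cS$, on $\rho$ or on $\delta$. Both $N^*(\rho,K\rho,\delta)$ and $\NF(\rho,K\rho,\delta)$ are non-increasing in $K$. Letting $j$ and $K$ grow therefore identifies the exact polynomial order of the sample size needed for accuracy $O(\rho)$.

\begin{corollary}\label{cor:exponent}
For each $d$, choose a norm on $\R^d$, a convex set $\cS_d$, and numbers $\rho_d>0$ and $\delta_d\le1/10$. Then
\[
\lim_{K\to\infty}\limsup_{d\to\infty}\frac{\log N^*(\rho_d,K\rho_d,\delta_d)}{\log d}
=\lim_{K\to\infty}\limsup_{d\to\infty}\frac{\log\big(1+\NF(\rho_d,K\rho_d,\delta_d)\big)}{\log d}.
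\]
The left-hand side is unchanged if the estimator must also handle the dependent data of Theorem \ref{thm:main}.
\end{corollary}

In this sense, martingale noise is no harder than independent noise in any norm.

\begin{remark}
Theorem \ref{thm:main} has two limitations. First, the estimator comes from a minimax argument. It depends on $\cS$, $\rho$ and $\delta$, and we make no claim about computing it. Second, \eqref{eq:main-upper} applies in particular to unperturbed data, but the matching lower bound concerns stable estimators. For arbitrary estimators we only obtain the lower bound with $\NF(0,K\rho,\delta)$. We do not know whether an unstable estimator can do substantially better for some norm.
\end{remark}

The upper bound is derived from a converse to Fano's inequality that holds in any metric space. It is presented in the next section, together with its consequences for uniform estimation and for testing.

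\subsection*{Related work}

For the Euclidean norm the optimal tradeoff was found in \cite{LM2}. Bartl and Mendelson \cite{BM} attain Gaussian rates for general classes of functions when the $L_2$ distances in the class are approximately known. Those distances are not centred, so the result does not cover an unrestricted mean when $N\ll d$. Besides $\ell_\infty$, the paper \cite{ACHLZ} determines the optimal expected error for all $\ell_p$ norms. Perturbations of the kind allowed in \eqref{eq:model} are a form of Wasserstein contamination; see \cite{ZJS}.

Entropy is known to determine minimax rates when the loss is comparable to an information distance. This goes back to Le Cam \cite{LC}, Birg\'e \cite{Bi} and Yang and Barron \cite{YB}; for constrained means in the Euclidean norm see Neykov \cite{Ne} and Peng, Prasadan and Neykov \cite{PPN}. For a real-valued linear functional on a convex model, two hypotheses are enough, by the work of Donoho and Liu \cite{DoLi} and Polyanskiy and Wu \cite{PW}. For general losses on convex models, Chen et al.\ \cite{CFHQRX} give upper and lower bounds that agree up to polynomial factors.

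Diakonikolas \cite{Di} asked for a quantity that characterizes the sample complexity of learning a family of distributions in total variation. The bounds of Yatracos \cite{Ya} are not tight in general, and Lechner and Ben-David \cite{LB} rule out characterizations by a scale-invariant dimension; see also \cite{HMS}. Corollary \ref{cor:uniform} below gives a scale-sensitive characterization of the agnostic version of the problem, up to a small power of the entropy.

Several ingredients of the proof are borrowed. Spending an entropy budget through the chain rule is the method of Russo and Van Roy \cite{RV}. It was combined with the minimax theorem in \cite{BDKP}, and applied to a compressed parameter in \cite{DV}. Conditioning on the failure event is Marton's argument \cite{Ma}, and the distributions $P'_l$ play the same role as in the sphere-packing bound of coding theory \cite{CK}. What we add is an iteration: the absence of a witness lets one compress the parameter, and each compression shrinks the entropy budget of the next round.

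\section{Estimators for arbitrary families of distributions}\label{sec:general}

Let $(\cX,\Delta)$ be a pseudo-metric space and let $\Omega$ be a standard Borel space. A \emph{graded family} assigns to each $x\in\cX$ and $\rho\ge0$ a set $\cP_x(\rho)$ of distributions on $\Omega$, in such a way that
\begin{description}
\item{$(1)$} each set $\cP_x(\rho)$ is convex;
\item{$(2)$} $\cP_x(\rho)\subset\cP_y(\rho')$ whenever $\rho'\ge\rho+\Delta(x,y)$.
\end{description}
The union of these sets over $x$ need not be convex. The sets defined by \eqref{eq:model} form a graded family. Any statistical model $(P_x)_{x\in\cX}$ generates one, by taking $\cP_x(\rho)$ to be the convex hull of $\{P_y:\Delta(x,y)\le\rho\}$. This amounts to letting the parameter fluctuate by $\rho$ from one observation to the next.

The quantities $N^*$ and $\NF$ are defined as before, with $\Delta$ in place of the norm. We call $(X_1,\ldots,X_N)$ an \emph{$(x,\rho)$-sample} if, almost surely, the conditional distribution of each $X_i$ given its predecessors belongs to $\cP_x(\rho)$. This section is concerned with the following problem.

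\begin{tcolorbox}
Given an $(x,\rho)$-sample with $x$ unknown, locate $x$ to within a constant multiple of $\rho$, using not many more observations than the Fano number.
\end{tcolorbox}

\begin{theorem}\label{thm:general}
Consider a graded family whose members have densities with respect to a $\sigma$-finite measure $\nu$. Let $\rho>0$, $K\ge2$, $H\ge1$, and let $j\ge1$ be an integer. Set $\rho_s=2(K+1)^{s-1}\rho$. Assume that $\cX$ is covered by at most $e^H$ balls of radius $\rho$, and that
\[
n>\max_{1\le s\le j}\NF(\rho_s,K\rho_s,\delta).
\]
Let $N=j\lceil15jnH^{1/j}\rceil$. Then there is an estimator $\wh x$ such that, for every $x\in\cX$ and every $(x,\rho)$-sample of size $N$, with probability at least $1-\delta$,
\[
\Delta(\wh x,x)\le4(K+1)^j\rho .
\]
\end{theorem}

For $j=1$ the theorem loses a factor $H$, as a union bound over pairwise tests would. The gain for larger $j$ comes from the following dichotomy. Suppose that we hold a list of $e^h$ candidates, one of which is close to $x$. Its identity carries at most $h$ units of information, so among the next $m$ observations there is one that reveals at most $h/m$. At that moment, most of the candidates predict nearly the same distribution for the next observation. Either they form a witness, or they fall into about $e^{nh/m}$ clusters. In the second case the centres of the clusters form a much shorter list.

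\begin{proof}
Write $\ell=\log(1/\delta)$, $m=\lceil15jnH^{1/j}\rceil$, $r=\rho_{j+1}-2\rho$ and $X^i=(X_1,\ldots,X_i)$. Let $\cN\subset\cX$ be a $\rho$-net with $|\cN|\le e^H$. By $(2)$, an $(x,\rho)$-sample is a $(u,2\rho)$-sample for every $u\in\cN$ with $\Delta(x,u)\le\rho$.

\medskip\noindent\emph{Step 1: reduction to a Bayesian problem.}
A \emph{scenario} is a triple $\theta=(u_\theta,\PP_\theta,A_\theta)$, in which $u_\theta\in\cN$, $\PP_\theta$ is the law of a $(u_\theta,2\rho)$-sample of size $N$, and $A_\theta\subset\Omega^N$ is an event with $\PP_\theta(A_\theta)\ge\delta$. Put $\QQ_\theta=\PP_\theta(\,\cdot\,|A_\theta)$, so that
\begin{equation}\label{eq:marton}
D(\QQ_\theta\|\PP_\theta)\le\ell .
\end{equation}
In Steps 2 and 3 we prove the following claim. If $\theta$ is a random scenario that takes finitely many values, and $X^N$ is drawn from $\QQ_\theta$, then there is an $\cN$-valued function $\wh u$ of $X^N$ with
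\begin{equation}\label{eq:claim}
\Pr\big(\Delta(\wh u,u_\theta)\le r\big)\ge\frac23 .
\end{equation}

Let us see why this is enough. Consider the measurable maps $\omega\mapsto\phi_\omega$ from $\Omega^N$ to the probability measures on $\cN$. They form a convex, weak-$*$ compact subset of $L_\infty(\nu^N)^{\cN}$. Let $B_u=\{v\in\cN:\Delta(u,v)\le r\}$. Since $\QQ_\theta$ has a density with respect to $\nu^N$, the payoff $\int\phi_\omega(B_{u_\theta})\,d\QQ_\theta(\omega)$ is affine and weak-$*$ continuous in $\phi$. By \eqref{eq:claim}, against any finite mixture of scenarios some $\phi$ has payoff at least $2/3$. By the minimax theorem \cite{Si}, a single $\phi$ has payoff at least $2/3$ in every scenario.

Let $\PP$ be the law of a $(u,2\rho)$-sample, and let $A=\{\omega:\phi_\omega(B_u)\le1/2\}$. If $\PP(A)\ge\delta$, then $(u,\PP,A)$ is a scenario with payoff at most $1/2$. Hence $\PP(A)<\delta$.

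Define $\wh x$ to be a point $v\in\cN$ that maximizes $\phi_\omega(B_v)$. Outside $A$, the sets $B_{\wh x}$ and $B_u$ both have mass larger than $1/2$, and so they intersect. Therefore $\Delta(\wh x,x)\le2r+\rho\le4(K+1)^j\rho$, as required.

\medskip\noindent\emph{Step 2: the lists.}
Fix a random scenario as in the claim. All probabilities now refer to the joint law of $(\theta,X^N)$. Set $h_s=H^{1-(s-1)/j}$, so that $h_1=H$ and $h_{j+1}=1$.

For $s=1,\ldots,j+1$ we construct a list $L_s\subset\cN$, which is a function of $X^{(s-1)m}$, and a label $U_s\in L_s\cup\{*\}$, which is a function of $(\theta,X^{(s-1)m})$. The symbol $*$ marks failure. They will satisfy
\begin{description}
\item{$(a)$} $|L_s|\le e^{h_s}$, and $|L_{j+1}|\le1$;
\item{$(b)$} $\Delta(U_s,u_\theta)\le\rho_s-2\rho$ whenever $U_s\ne*$;
\item{$(c)$} $\Pr(U_s=*)\le(s-1)/(3j)$.
\end{description}
This implies \eqref{eq:claim}: take $\wh u$ to be the element of $L_{j+1}$, or any fixed point of $\cN$ if that list is empty. To start, put $L_1=\cN$ and $U_1=u_\theta$.

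\medskip\noindent\emph{Step 3: shortening a list.}
Suppose that $L_s$ and $U=U_s$ have been constructed for some $s\le j$, and consider a time $i$ with $(s-1)m\le i<sm$. Let $P_{\theta,i}$ and $Q_{\theta,i}$ be the conditional distributions of $X_{i+1}$ given $X^i$ under $\PP_\theta$ and under $\QQ_\theta$, respectively. For each value $u$ of $U$ that has positive conditional probability given $X^i$, define the finite mixtures
\[
P_{u,i}=\E\big[P_{\theta,i}\,\big|\,U=u,X^i\big],\qquad
P'_{u,i}=\E\big[Q_{\theta,i}\,\big|\,U=u,X^i\big],
\]
and let $Q_i=\E[Q_{\theta,i}\,|\,X^i]$. Thus $P'_{u,i}$ is the distribution of $X_{i+1}$ given $U=u$ and $X^i$, while $Q_i$ is its distribution given $X^i$ alone.

Almost surely $P_{\theta,i}\in\cP_{u_\theta}(2\rho)$. If $U=u\ne*$, then $(b)$ and $(2)$ give $P_{\theta,i}\in\cP_u(\rho_s)$. By $(1)$,
\begin{equation}\label{eq:member}
P_{u,i}\in\cP_u(\rho_s)\qquad\text{for }u\ne* .
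\end{equation}

Set
\[
a_i=\E\,D(P'_{U,i}\|Q_i)\qquad\text{and}\qquad b_i=\E\,D(P'_{U,i}\|P_{U,i}).
\]
The first is a conditional mutual information. Writing $\Ent$ for Shannon entropy, we have $a_i=\Ent(U|X^i)-\Ent(U|X^{i+1})$. Summing over the $m$ values of $i$ and using $(a)$,
\[
\sum_ia_i\le\log(e^{h_s}+1)\le2h_s .
\]
For the second, joint convexity of the divergence gives $b_i\le\E\,D(Q_{\theta,i}\|P_{\theta,i})$. By the chain rule and \eqref{eq:marton}, $\sum_ib_i\le\ell$. Since $h_s/h_{s+1}=H^{1/j}$, there is a non-random time $i$ for which
\begin{equation}\label{eq:time}
\frac{2na_i}{h_{s+1}}+\frac{nb_i}{\ell}\le\frac{4nH^{1/j}+n}{m}\le\frac1{3j}.
\end{equation}
At that time, proceed as follows, breaking ties by a fixed ordering of $\cN$.

\begin{tcolorbox}
\begin{description}
\item{$\bullet$} Let $T$ be the set of $u\in L_s$ that have positive conditional probability given $X^i$ and satisfy
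\[
D(P'_{u,i}\|Q_i)\le\frac{h_{s+1}}{2n}\qquad\text{and}\qquad D(P'_{u,i}\|P_{u,i})\le\frac{\ell}{n}.
\]
\item{$\bullet$} Let $L_{s+1}$ be a maximal subset of $T$ whose mutual distances exceed $K\rho_s$.
\item{$\bullet$} If $U_s\in T$, let $U_{s+1}$ be a point of $L_{s+1}$ nearest to $U_s$. Otherwise set $U_{s+1}=*$.
\end{description}
\end{tcolorbox}

The sets $T$ and $L_{s+1}$ are measurable functions of $X^i$. By Markov's inequality and \eqref{eq:time}, $\Pr(U_s\in L_s\setminus T)\le1/(3j)$, which gives $(c)$. By maximality, $\Delta(U_{s+1},U_s)\le K\rho_s=\rho_{s+1}-\rho_s$ when $U_s\in T$, which gives $(b)$.

Finally, let $M=|L_{s+1}|$, and suppose that $M\ge e^{h_{s+1}/2}$. Then $M\ge2$. By \eqref{eq:member} and the definition of $T$, the points of $L_{s+1}$ and the distributions $P_{u,i}$, $P'_{u,i}$, $Q_i$ form a witness for $n$. This contradicts $n>\NF(\rho_s,K\rho_s,\delta)$. Hence $M<e^{h_{s+1}/2}$ almost surely. For $s=j$ this reads $M<\sqrt e$, so $(a)$ holds as well.
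\end{proof}

In applications we use the following property, which is immediate from \eqref{eq:witness}: for $k\ge1$,
\begin{equation}\label{eq:delta}
\NF(\rho,\epsilon,\delta/k)\le(1+\log k)\,\NF(\rho,\epsilon,\delta).
\end{equation}

The first application is to uniform estimation of means. Let $F$ be a class of measurable functions from $\Omega$ to $[0,1]$, and put $\Delta(P,P')=\sup_{f\in F}|\E_Pf-\E_{P'}f|$. Let $\cX$ be any family of densities with respect to $\nu$, and let $\cP_x(\rho)$ consist of all densities within distance $\rho$ of $x$. This is a graded family.

Denote by $N_K(\epsilon,\delta)$ the smallest sample size for which some estimator $\wh\Phi$ satisfies, for every density $P$ and with probability at least $1-\delta$,
\[
\sup_{f\in F}|\wh\Phi(f)-\E_Pf|\le K\max\{\epsilon,\Delta(P,\cX)\}.
\]
When $F$ consists of all indicator functions, this is the usual problem of agnostic learning in total variation. Set
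\[
\Lambda_K(\epsilon,\delta)=\sup_{\rho\ge\epsilon}\NF(\rho,K\rho,\delta).
\]

\begin{corollary}\label{cor:uniform}
There is an absolute constant $c$ for which the following holds. Let $\epsilon\le1$ and $H\ge1$, and let $\cX$ be covered by at most $e^H$ balls of radius $\epsilon$. Then for all $K\ge2$ and $j\ge1$,
\begin{align*}
N_K(\epsilon,\delta)&\ge\tfrac1{30}\,\Lambda_{2K+2}(\epsilon,\delta),\\
N_{25(K+1)^j}(\epsilon,\delta)&\le c\,j^2H^{1/j}\log\log(10/\epsilon)\,\big(1+\Lambda_K(\epsilon,\delta)\big).
\end{align*}
\end{corollary}

\begin{proof}
If $P\in\cP_x(\rho)$ and $\rho\ge\epsilon$, then a successful $\wh\Phi$ is within $(K+1)\rho$ of $x$. The first inequality therefore follows from Theorem \ref{thm:lower} below.

For the second we use Lepski's method. Let $k=\lceil\log_2(2/\epsilon)\rceil$, $K'=4(K+1)^j$ and $\tau_l=2^l\epsilon$ for $l=1,\ldots,k$. Let $\wh x_l$ be the estimator of Theorem \ref{thm:general} for radius $\tau_l$ and confidence parameter $\delta/k$. All of them are computed from the same sample, and by \eqref{eq:delta} the stated sample size is enough. Output $\wh x_l$ for the smallest $l$ such that $\Delta(\wh x_l,\wh x_{l'})\le2K'\tau_{l'}$ for every $l'\ge l$.

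Let $l^*$ be the first index with $\tau_{l^*}>\Delta(P,\cX)$, and choose $x\in\cX$ with $\Delta(P,x)\le\tau_{l^*}$. With probability at least $1-\delta$, we have $\Delta(\wh x_l,x)\le K'\tau_l$ for all $l\ge l^*$. On that event the selected index is at most $l^*$, so the output is within $(3K'+1)\tau_{l^*}$ of $P$. It remains to note that $\tau_{l^*}\le2\max\{\epsilon,\Delta(P,\cX)\}$ and $6K'+2\le25(K+1)^j$.
\end{proof}

When the parameter is discrete, the growth of the radius is harmless and no perturbation is involved. Let ${\cal H}_1,\ldots,{\cal H}_k$, with $k\ge3$, be convex sets of densities. Equip $\{1,\ldots,k\}$ with the discrete metric. Put $\cP_x(\rho)={\cal H}_x$ for $\rho<1$, and let $\cP_x(\rho)$ consist of all densities for $\rho\ge1$. Apply Theorem \ref{thm:general} with $K=2$, $H=\log k$, $j=\lceil\log(eH)\rceil$ and $\rho<3^{-j}/4$. Together with Theorem \ref{thm:lower}, this gives the following.

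\begin{corollary}\label{cor:testing}
Let $N^*$ be the number of observations needed to identify the correct hypothesis ${\cal H}_x$ with probability $1-\delta$, and let $\NF=\NF(0,1/2,\delta)$. Then, for an absolute constant $c$,
\[
\tfrac1{30}\,\NF\le N^*\le c\,\big(\log(e\log k)\big)^2\,(1+\NF).
\]
\end{corollary}

In comparison, pairwise Hellinger distances determine $N^*$ only up to a factor $\log k$.

\section{The upper bound for a general norm}

Here we prove \eqref{eq:main-upper}. Two assumptions of Theorem \ref{thm:general} have to be arranged: the parameter set must have finite entropy, and the distributions must have densities. A crude preliminary estimate takes care of the first, and rounding takes care of the second.

We may assume that $n=1+\NF(\rho,K\rho,\delta)$ is finite. Let the data be an $(x,\rho)$-sample. Write $\ell=\log(1/\delta)$, and from now on let $R^2=\sup\{\inr{\Sigma t,t}:\Sigma\in\cS,\ t\in{\cal B}^\circ\}$.

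We first show that
\begin{equation}\label{eq:twopoint}
2R\sqrt{e^{\ell/n}-1}\le K\rho .
\end{equation}
Take $\Sigma\in\cS$ and $t\in{\cal B}^\circ$ with $\inr{\Sigma t,t}>0$, and put $v=\Sigma t/\inr{\Sigma t,t}^{1/2}$. Then $v\otimes v\preceq\Sigma$ and $\|v\|\ge\inr{\Sigma t,t}^{1/2}$. Let $p=1-e^{-\ell/n}$. Let $P_\pm$ give mass $p$ to $\pm v/\sqrt{p(1-p)}$ and mass $1-p$ to the origin. These two distributions have covariance $v\otimes v$ and means $\pm\sqrt{e^{\ell/n}-1}\,v$. If $P'_+$, $P'_-$ and $Q$ are all the point mass at the origin, then \eqref{eq:witness} holds. Since $n>\NF(\rho,K\rho,\delta)$, the two means are at most $K\rho$ apart, and \eqref{eq:twopoint} follows.

Turning to the preliminary estimate, Auerbach's lemma provides a basis $t_1,\ldots,t_d\in{\cal B}^\circ$ such that $\|y\|\le\sum_k|\inr{t_k,y}|$ for all $y$. Set $b=\lceil\min\{n,\ell\}\rceil$. Form $2b$ consecutive blocks of $\lceil n/\ell\rceil$ observations each, which uses at most $8n$ observations. Define $\wt x$ by letting $\inr{t_k,\wt x}$ be a median of the block means of $\inr{t_k,X_i}$.

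Fix $k$ and $z>0$. Conditionally on the earlier blocks, a block mean differs from $\inr{t_k,x}$ by more than $\rho+z$ with probability at most $\sigma^2/z^2$, where $\sigma$ is as follows.
\begin{description}
\item{$\bullet$} If $n\le\ell$, each block is a single observation, and Chebyshev's inequality for $W$ allows $\sigma=R$.
\item{$\bullet$} If $n>\ell$, we use that $\inr{t_k,X_i-x}$ has conditional mean at most $\rho$ in absolute value and conditional standard deviation at most $R+\rho$. By orthogonality of martingale differences, we may take $\sigma=(R+\rho)\sqrt{\ell/n}$.
\end{description}
In the first case, $e^{\ell/b}\le2(e^{\ell/n}-1)$. In the second, $e^{\ell/b}\le e$, and $\sigma\le K\rho$ by \eqref{eq:twopoint}. So in both cases \eqref{eq:twopoint} yields $\sigma^2e^{\ell/b}\le3(K\rho)^2$.

Take $z=5\sqrt d\,K\rho$. The probability that at least $b$ of the blocks deviate by more than $\rho+z$ is at most
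\[
\left(\frac{4\sigma^2}{z^2}\right)^b\le\left(\frac{e^{-\ell/b}}{2d}\right)^b\le\frac{\delta}{2d}.
\]
By a union bound over $k$, with probability at least $1-\delta/2$,
\begin{equation}\label{eq:crude}
\|\wt x-x\|\le d(\rho+z)\le6d^{3/2}K\rho .
\end{equation}

Next, let $\psi$ be a measurable map from $\R^d$ to a countable subset $\Omega\subset\R^d$, with $\|\psi(y)-y\|\le\rho$ for all $y$. Replace each remaining observation $X_i$ by $\psi(X_i-\wt x)$. Conditionally on the observations used so far, the result is an $(x-\wt x,2\rho)$-sample with values in $\Omega$.

Let $\cX$ be the ball of radius $6d^{3/2}K\rho$ about the origin. Consider the graded family on $\cX$ that consists of those distributions \eqref{eq:model} that are supported on $\Omega$. Its members have densities with respect to the counting measure. By the volumetric estimate, $\cX$ is covered by at most $e^H$ balls of radius $2\rho$, where $H=d\log(7d^2K)$.

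It remains to bound the Fano numbers of this family, which are no larger than those of \eqref{eq:model}. For $\rho'\ge\rho$, dilation by the factor $\rho/\rho'$ preserves divergences and can only decrease covariances. It therefore turns a witness at scale $(\rho',K\rho')$ into a witness at scale $(\rho,K\rho)$. Combined with \eqref{eq:delta}, this shows that
\[
\NF(\rho',K\rho',\delta/2)\le2\NF(\rho,K\rho,\delta)<2n\qquad\text{for every }\rho'\ge\rho .
\]

Now apply Theorem \ref{thm:general} with $2\rho$, $\delta/2$ and $2n$ in place of $\rho$, $\delta$ and $n$. On the event \eqref{eq:crude}, it estimates $x-\wt x$ to within $8(K+1)^j\rho$, with conditional probability at least $1-\delta/2$. Adding $\wt x$ gives the required estimator. The total number of observations is at most
\[
8n+j\lceil30jnH^{1/j}\rceil\le40j^2H^{1/j}n ,
\]
which proves \eqref{eq:main-upper}. \qed

\section{Lower bounds}\label{sec:lower}

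In this section we verify that the Fano number is a lower bound, and then show that the loss in Theorem \ref{thm:general} is of the right form. The first argument is a standard change of measure, and it contains \eqref{eq:main-lower}.

\begin{theorem}\label{thm:lower}
For every graded family, $N^*(\rho,\epsilon/2,\delta)\ge\NF(\rho,\epsilon,\delta)/30$. This remains true for estimators that take values in a pseudo-metric space containing $\cX$.
\end{theorem}

\begin{proof}
Let $\kl(p,q)$ be the divergence between Bernoulli distributions with parameters $p$ and $q$. We have
\begin{equation}\label{eq:kl}
\kl\big(\tfrac34,e^{-k}\big)>\frac k{30}\ \text{ for }k\ge\log2,\qquad
\kl\big(\tfrac14,e^{-k}\big)>\frac k{30}\ \text{ for }k\ge\log10 .
\end{equation}
Indeed, at the left endpoints the two functions exceed $0.13$ and $0.09$, respectively, and their derivatives in $k$ are at least $1/2$ and $1/6$.

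Take a witness for $n$, and suppose that an estimator $\wh x$ has accuracy $\epsilon/2$ and confidence $1-\delta$ with $N\le n/30$ observations. The events $A_l=\{\Delta(\wh x,x_l)\le\epsilon/2\}$ are disjoint, so $Q^N(A_l)\le1/M$ for some $l$.

If $(P'_l)^N(A_l)\ge3/4$, the data processing inequality gives
\[
\kl\big(\tfrac34,\tfrac1M\big)\le N\,D(P'_l\|Q)\le\frac{\log M}{30}.
\]
Otherwise $(P'_l)^N(A_l^c)\ge1/4$, while $P_l^N(A_l^c)\le\delta$. In that case
\[
\kl\big(\tfrac14,\delta\big)\le N\,D(P'_l\|P_l)\le\frac{\log(1/\delta)}{30}.
\]
Both conclusions contradict \eqref{eq:kl}.
\end{proof}

In view of Corollary \ref{cor:testing}, one might hope to keep a constant factor in the accuracy and lose only a power of $\log H$ in the sample size. For general graded families this is impossible, already for learning in total variation. The example says nothing about whether the loss can be reduced for the particular family \eqref{eq:model}.

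\begin{theorem}\label{thm:sharp}
Let $K=16$, $\delta=1/10$, $j\ge1$ and $\rho=1/(20\cdot17^j)$. There are a constant $C_j$, and finite families $\cX$ of distributions with $H=\log|\cX|$ arbitrarily large, for which the graded family of total variation balls satisfies
\[
\sup_{\rho'\ge\rho}\NF(\rho',K\rho',\delta)\le C_j
\qquad\text{and}\qquad
N^*\big(\rho,4(K+1)^j\rho,\delta\big)\ge H^{1/(8j)} .
\]
\end{theorem}

\begin{proof}
The construction nests Shamir's secret sharing scheme \cite{Sh}. Let $J$ be the smallest integer with $2^{-(J-1)}\le16\rho$; then $J\le7j$. Let $t$ be a large integer, let $q_1$ be a power of two in $[64t^2,128t^2]$, and set $q_{i+1}=q_i^{t+1}$. Identify the field $\FF_{q_{i+1}}$, as a set, with the set of polynomials of degree at most $t$ over $\FF_{q_i}$.

Consider the sequences $f=(f_1,\ldots,f_J)$ in which $f_i$ is a polynomial of degree at most $t$ over $\FF_{q_i}$, and $f_{i+1}(0)=f_i$ for $i<J$. Each such sequence defines a distribution as follows. With probability $2^{-i}$, for $i=1,\ldots,J$, choose a uniform nonzero $a\in\FF_{q_i}$ and output $(i,a,f_i(a))$. With the remaining probability output a fixed symbol. Let $\cX$ be the family of these distributions. For large $t$,
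\[
H=(t+1)^J\log q_1\le t^{8j}.
\]

We first show that $t$ observations do not suffice for accuracy $4(K+1)^j\rho=1/5$. Let $f$ be uniformly distributed, and condition on the pairs $(i,a)$ that occur in the sample. Given $f_1,\ldots,f_{i-1}$, the polynomial $f_i$ is uniform among those with a prescribed constant term. Its values at $t$ or fewer nonzero points are therefore independent of $f_1,\ldots,f_{i-1}$. In the same way, the observed values of $f_1$ are independent of $f_1(0)$. It follows that the whole sample is independent of $f_1(0)$.

Two members of $\cX$ with different $f_1$ are at distance at least $\frac12\big(1-t/(q_1-1)\big)>2/5$. So an estimate with accuracy $1/5$ determines $f_1(0)$, and it is correct with probability at most $1/q_1$. Hence $N^*>t\ge H^{1/(8j)}$.

To bound the Fano number, take $\rho'\ge\rho$ and a witness for $n$ at scale $(\rho',16\rho')$, with points $f^{(1)},\ldots,f^{(M)}$. Necessarily $16\rho'<1$. Let $i$ be the smallest integer with $2^{-i}\le16\rho'$, so that $1\le i<J$. Put $w=2^{-(i+1)}$ and $q=q_{i+1}$. Then $4\rho'<w\le8\rho'$.

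Two sequences with the same $f_i$ agree at all levels up to $i$, and so their distributions are within $2^{-i}\le16\rho'$ of each other. Consequently the $f_i^{(l)}$ are distinct. In particular $M\le q$, and the polynomials $g_l=f^{(l)}_{i+1}$ are distinct.

Since distinct polynomials agree in at most $t$ points, a random point $(i+1,a,g_l(a))$ lies, on average, on at most $2Mt/q$ of the other graphs. Let $A_l$ be the set of such points that lie on at most $8Mt/q$ other graphs. By Markov's inequality,
\[
P_l(A_l)\ge\tfrac34w-\rho'\ge\tfrac12w .
\]
No point belongs to more than $1+8Mt/q$ of the sets $A_l$. Since $8t\le\sqrt q$ and $M\le q$, there is an index $l$ with
\[
Q(A_l)\le\frac1M+\frac{8t}{q}\le\frac2{\sqrt M}.
\]

Suppose that $n\ge20/w^2$. By Pinsker's inequality, each of $P'_1,\ldots,P'_M$ is within $w/4$ of the corresponding one of $P_1,\ldots,P_M$ in total variation. Thus $P'_l(A_l)\ge w/4$, and the data processing inequality gives
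\[
\frac{\log M}{n}\ge D(P'_l\|Q)\ge\frac w8\log M-2\log2 .
\]
If $\log M\ge32/w$, this forces $n\le16/w$, a contradiction. So $\log M<32/w$, and another use of Pinsker's inequality yields
\[
w<14\rho'<\mathrm{TV}(P_1,P_2)\le\frac w2+2\sqrt{\frac{16}{wn}} .
\]
This implies $n\le256/w^3$. Since $w\ge2^{-J}$, we conclude that in all cases $n\le256\cdot8^J$, a bound that depends only on $j$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{ACHLZ} I.~Aden-Ali, Y.~Cherapanamjeri, M.~M.~H{\o}gsgaard, K.~G.~Larsen and N.~Zhivotovskiy. Phase transitions in heavy-tailed mean estimation under $\ell_p$ norms. arXiv:2611.20176, 2026.

\bibitem{BM} D.~Bartl and S.~Mendelson. Uniform mean estimation via generic chaining. arXiv:2502.15116, 2025.

\bibitem{Bi} L.~Birg\'e. Approximation dans les espaces m\'etriques et th\'eorie de l'estimation. \emph{Z. Wahrsch. Verw. Gebiete}, 65, 1983.

\bibitem{BDKP} S.~Bubeck, O.~Dekel, T.~Koren and Y.~Peres. Bandit convex optimization: $\sqrt T$ regret in one dimension. \emph{COLT}, 2015.

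\bibitem{CFHQRX} F.~Chen, D.~J.~Foster, Y.~Han, J.~Qian, A.~Rakhlin and Y.~Xu. Assouad, Fano, and Le Cam with interaction: a unifying lower bound framework and characterization for bandit learnability. arXiv:2410.05117, 2024.

\bibitem{CK} I.~Csisz\'ar and J.~K\"orner. \emph{Information Theory: Coding Theorems for Discrete Memoryless Systems}. Cambridge University Press, second edition, 2011.

\bibitem{DL} J.~Depersin and G.~Lecu\'e. Optimal robust mean and location estimation via convex programs with respect to any pseudo-norms. arXiv:2102.00995, 2021.

\bibitem{Di} I.~Diakonikolas. Learning structured distributions. In \emph{Handbook of Big Data}, CRC Press, 2016.

\bibitem{DV} S.~Dong and B.~Van Roy. An information-theoretic analysis for Thompson sampling with many actions. \emph{NeurIPS}, 2018.

\bibitem{DoLi} D.~L.~Donoho and R.~C.~Liu. Geometrizing rates of convergence, II. \emph{Ann. Statist.}, 19, 1991.

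\bibitem{HMS} R.~Holzman, S.~Moran and A.~Shlimovich. Uniform laws of large numbers in product spaces. arXiv:2603.24493, 2026.

\bibitem{LC} L.~Le Cam. Convergence of estimates under dimensionality restrictions. \emph{Ann. Statist.}, 1, 1973.

\bibitem{LB} T.~Lechner and S.~Ben-David. Inherent limitations of dimensions for characterizing learnability of distribution classes. \emph{COLT}, 2024.

\bibitem{LM} G.~Lugosi and S.~Mendelson. Near-optimal mean estimators with respect to general norms. \emph{Probab. Theory Related Fields}, 175, 2019.

\bibitem{LM2} G.~Lugosi and S.~Mendelson. Sub-Gaussian estimators of the mean of a random vector. \emph{Ann. Statist.}, 47, 2019.

\bibitem{Ma} K.~Marton. A simple proof of the blowing-up lemma. \emph{IEEE Trans. Inform. Theory}, 32, 1986.

\bibitem{Ne} M.~Neykov. On the minimax rate of the Gaussian sequence model under bounded convex constraints. arXiv:2201.07329, 2022.

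\bibitem{PPN} T.~Peng, A.~Prasadan and M.~Neykov. Robust mean estimation under star-shaped constraints with heavy-tailed noise. arXiv:2604.05063, 2026.

\bibitem{PW} Y.~Polyanskiy and Y.~Wu. Dualizing Le Cam's method for functional estimation, with applications to estimating the unseens. arXiv:1902.05616, 2019.

\bibitem{RV} D.~Russo and B.~Van Roy. An information-theoretic analysis of Thompson sampling. \emph{J. Mach. Learn. Res.}, 17, 2016.

\bibitem{Sh} A.~Shamir. How to share a secret. \emph{Comm. ACM}, 22, 1979.

\bibitem{Si} M.~Sion. On general minimax theorems. \emph{Pacific J. Math.}, 8, 1958.

\bibitem{YB} Y.~Yang and A.~Barron. Information-theoretic determination of minimax rates of convergence. \emph{Ann. Statist.}, 27, 1999.

\bibitem{Ya} Y.~G.~Yatracos. Rates of convergence of minimum distance estimators and Kolmogorov's entropy. \emph{Ann. Statist.}, 13, 1985.

\bibitem{ZJS} B.~Zhu, J.~Jiao and J.~Steinhardt. Generalized resilience and robust statistics. \emph{Ann. Statist.}, 50, 2022.

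\end{thebibliography}

\end{document}
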